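\documentclass[12pt,a4paper]{scrartcl}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\grass}{\mathcal{G}^k_{or}(M)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}

\title{Pestov's Identity for measurable functions and ergodicity of frame flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

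\begin{document}
\maketitle

\begin{abstract}
We prove that Pestov's Identity on the frame bundle holds for flow-invariant functions which are only square integrable, on every closed manifold with non-positive curvature operator. We deduce that the ergodic components of the frame flow are the holonomy bundles, provided that no de Rham factor is a non-symmetric $6$-manifold with holonomy $SO(6)$. No pinching, strict negativity or rank condition is needed. In particular, the frame flow of every closed oriented locally irreducible $3$-manifold of non-positive sectional curvature is ergodic. For two frame flows acting together there is no exception. This answers a question of Egidi on the density of orbits of intrinsic parallel transport on Grassmannians.
\end{abstract}

\tableofcontents

\section{Introduction}

Pestov's Identity turns a sign condition on the curvature into an energy estimate for the geodesic vector field. It is at the basis of tensor tomography \cite{PS} and of spectral rigidity in negative curvature \cite{CS}. Egidi \cite{Egidi} lifted it to frame bundles, and it has since become a main tool in the ergodic theory of frame flows (see \cite{CLMS}, \cite{CLMS2}).

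Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\geq2$ and let $P=P^nM$ be its bundle of orthonormal frames, with its natural smooth measure. The $i$-th frame flow $F^i_t$ moves a frame by parallel transport along the geodesic tangent to its $i$-th vector, and $F^1_t$ is called \emph{the} frame flow. These flows preserve each \emph{holonomy bundle}, that is, each set of frames obtained from a given one by parallel transport along arbitrary curves. The basic question is whether this is the only obstruction to ergodicity.

In negative sectional curvature, Brin conjectured that the frame flow on oriented frames is ergodic whenever the holonomy group is $SO(n)$ \cite[Conjecture 2.9]{Brin}. Brin and Gromov \cite{BG} proved ergodicity for odd $n\neq7$. In the other dimensions it was obtained under pinching conditions by Brin and Karcher \cite{BK}, Burns and Pollicott \cite{BP}, Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS}, and most recently by Zhang and Zhang \cite{ZZ}, who reached strict $1/4$-pinching. All these proofs use that the geodesic flow is Anosov. This makes the ergodic components smooth subbundles, to which topology and integral identities can be applied.

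In non-positive curvature this regularity is not available, and much less is known outside the locally symmetric case \cite{Moore}. Even for the geodesic flow, ergodicity was obtained only recently for surfaces by Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW}, and for real-analytic rank one metrics by Liu and Liu \cite{LL}. Lefeuvre \cite{Lefeuvre} proved regularity results for invariant $L^2$-functions on surfaces, and Constantine \cite{Constantine} studied the dynamics of the $2$-frame flow in rank one. The result closest to ours is \cite[Theorem 1.1]{Egidi}. It assumes that the curvature operator $\cR$ is non-positive and concerns \emph{smooth} functions on Grassmannians.

In this article we determine the measurable invariants of the frame flow under the same assumption. We call $u\in L^2(P)$ \emph{parallel} if it is invariant under all of $F^1_t,\dots,F^n_t$ or, equivalently, if it is essentially constant on almost every holonomy bundle.

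\begin{thm}\label{thm:main}
Let $M$ be a closed connected Riemannian manifold with $\cR\leq0$, and let $u\in L^2(P)$.
\begin{itemize}
\item[(i)] Assume that no de Rham factor of the universal cover of $M$ is a non-symmetric $6$-manifold with holonomy group $SO(6)$. If $u$ is invariant under $F^1_t$, then $u$ is parallel. The frame flow is ergodic on almost every holonomy bundle.
\item[(ii)] Without this assumption, if $u$ is invariant under $F^1_t$ and $F^2_t$, then $u$ is parallel.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:ergodic}
The frame flow of a closed connected Riemannian manifold $M$ is ergodic
\begin{itemize}
\item[(i)] on oriented frames, if $\cR\leq0$, $n\neq6$ and the holonomy group is $SO(n)$;
\item[(ii)] on unitary frames, if $\cR\leq0$, $n=2m$ and the holonomy group is $U(m)$;
\item[(iii)] on oriented frames, if $M$ is an oriented $3$-manifold of non-positive sectional curvature with irreducible universal cover.
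\end{itemize}
\end{cor}

The metric may be flat on open sets, and (iii) includes the non-positively curved graph manifolds, which need not have any point where all curvatures are negative. For $n\geq4$ the condition $\cR\leq0$ is not implied by negative sectional curvature, so Brin's conjecture in its original form is not settled here.

Our second application concerns the Grassmannian $\grass$ of oriented tangent $k$-planes. Following \cite{Egidi}, the parallel transport of a plane along a geodesic is \emph{intrinsic} if the geodesic is tangent to the plane. Let $I(A)$ be the set of planes reached from $A$ by finitely many intrinsic transports, and let $G(A)$ be the set of all parallel translates of $A$. Egidi asked whether $I(A)$ is dense in $G(A)$ for a dense set of planes $A$, and noted that this holds for flat tori and in constant negative curvature \cite[Section 5.2]{Egidi}. The answer is yes in all cases.

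\begin{thm}\label{thm:grass}
Let $M$ be a closed connected Riemannian manifold with $\cR\leq0$ and let $1\leq k\leq n$. Every function in $L^2(\grass)$ which is invariant under intrinsic parallel transport is parallel, and $I(A)$ is dense in $G(A)$ for almost every $A\in\grass$.
\end{thm}

The proof has two main ingredients. The first is an approximation result. If an invariant $L^2$-function is truncated at frequency $r$, its derivative along the flow tends to zero for general reasons. We show that in non-positive curvature this derivative is $o(r^{-1/2})$, which is the rate needed to pass to the limit in Pestov's Identity. The argument uses a positive commutator, in the spirit of the Kato--Putnam theorem \cite{Kato}. The passage to the limit uses the localisation of the identity in spherical harmonics, due to Paternain, Salo and Uhlmann \cite{PSU} and, for vector bundles, to these authors and Guillarmou \cite{GPSU}.

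The second ingredient replaces the topology of structure groups on spheres, which does not apply to measurable subbundles. The idea of testing an invariant reduction of the frame bundle with a twisted Pestov Identity comes from \cite{CLMS}. We observe that the identity depends only on the quadratic form which the chosen representation induces on the Lie algebra, and that it does so linearly. It therefore holds for all invariant quadratic forms, and ergodicity is reduced to an inequality between weights.

The article is organised as follows. Section \ref{sec:geometry} fixes the notation. Section \ref{sec:approx} contains the approximation result, and Section \ref{sec:pestov} the identity for $L^2$-functions. In Section \ref{sec:holonomy} we restrict the identity to holonomy bundles and prove Theorem \ref{thm:main} and Corollary \ref{cor:ergodic}. Theorem \ref{thm:grass} is proved in Section \ref{sec:grass}.

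\section{The frame bundle, its holonomy bundles and differential operators}\label{sec:geometry}

We assume $\cR\leq0$ throughout. The sign convention is such that $\ip{\cR(v\wedge w)}{v\wedge w}$ is the sectional curvature for orthonormal $v,w$. The letter $c$ denotes constants which may change from line to line, and $\|\cdot\|$ is the $L^2$-norm.

\subsection{Geometry of the frame bundle}

The group $O(n)$ acts on the right on frames $f=(v_1,\dots,v_n)\in P$. Let $E_{ij}\in\fk o(n)$ send $e_i$ to $e_j$, $e_j$ to $-e_i$ and the other basis vectors to zero, with $E_{ii}=0$. We declare the $E_{ij}$, $i<j$, orthonormal, so that $\fk o(n)\cong\ext2\R^n$. Let $L_{ij}$ be the vertical vector field generated by $E_{ij}$, and let $X_i$ be the generator of $F^i_t$. These vector fields are divergence free. For distinct $i,j,l$ the structure equations are
\begin{equation}\label{eq:structure}
\begin{gathered}
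{}[L_{ij},X_i]=X_j,\qquad [L_{ij},X_j]=-X_i,\qquad [L_{ij},X_l]=0,\\
R_{ij}:=[X_i,X_j]=\sum_{a<b}\ip{\cR(v_i\wedge v_j)}{v_a\wedge v_b}L_{ab}.
\end{gathered}
\end{equation}

The holonomy group of the universal cover is the product of those of its de Rham factors. A non-flat factor is not Ricci flat, since $\cR\leq0$. By Berger's theorem it is symmetric or has holonomy $SO(m+1)$, $U(m+1)$ or $Sp(m+1)Sp(1)$, and in each case the holonomy group has finite index in its normaliser \cite[Chapter 10]{Besse}. The deck transformations which are translations of the Euclidean factor form a lattice in that factor \cite{Eberlein}. Hence the linear action of $\pi_1(M)$ on the Euclidean factor is finite. It follows that the holonomy group of $M$ is compact, and that it is connected after passing to a finite cover.

Fix a holonomy bundle $\cH_0$. The others are the bundles $\cH_0g$ with $g\in O(n)$, and the expression ``almost every holonomy bundle'' refers to Haar measure in $g$. Each holonomy bundle $\cH$ is a compact principal bundle with structure group $G\subset O(n)$ conjugate to the holonomy group. It carries a smooth probability measure preserved by the $X_i$, and the average of these measures over $g$ is the normalised measure of $P$.

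\begin{lemma}\label{lem:parallel}
If $u\in L^2(\cH)$ and $X_iu=0$ for all $i$, then $u$ is constant.
\end{lemma}

\begin{proof}
The hypothesis is $G$-invariant, so we may assume that $u$ is an eigenfunction of the Casimir operator of $G$. Then $u$ is smooth by elliptic regularity. It is constant along horizontal curves, and these connect any two points of $\cH$.
\end{proof}

\subsection{Differential operators}

Let $\mathcal B=(-\cR)^{1/2}$, a continuous field of endomorphisms of $\ext2TM$. For a smooth function $w$ on $P$ with values in a Euclidean space $V$ we set
\[
\nabla w=(X_1w,\dots,X_nw),\qquad Dw=\sum_{i<j}\mathcal B(v_i\wedge v_j)\otimes L_{ij}w .
\]
Then $\|Dw\|^2=-\sum_{i<j}\ip{R_{ij}w}{L_{ij}w}$. The quadratic forms $\|\nabla w\|^2$ and $\|Dw\|^2$ are $O(n)$-invariant. The operator $D$ is closable because $\mathcal B$ is constant along the fibres. We denote by $\cW\subset L^2$ the completion of the smooth functions for the norm $\|w\|+\|\nabla w\|+\|Dw\|$.

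The image of $\mathcal B$ lies in the holonomy algebra. So $\nabla$ and $D$ differentiate only along holonomy bundles, and the same definitions make sense on each $\cH$.

Let $k\in\{0,1,2\}$ and $N=\operatorname{span}(e_{k+1},\dots,e_n)$. Let $V$ be a representation of $O(N)$; all representations are finite dimensional and orthogonal. We call $w$ \emph{equivariant} if $w(fh)=h^{-1}w(f)$ for all $h\in O(N)$. In that case $L_{ij}w=-E_{ij}w$ for $i,j>k$. For $\beta=(\beta_j)$ with $\beta_j\in V$ we define
\[
S_kw=\sum_{k<i<j}\mathcal B(v_i\wedge v_j)\otimes E_{ij}w,\qquad
Q(\beta)=\sum_{i,j>k}\ip{\beta_i}{E_{ij}\beta_j}.
\]
Integration by parts gives $\ip{R_{ij}w}{E_{ij}w}=2\ip{X_iw}{E_{ij}X_jw}$ for smooth $w$. Therefore
\begin{equation}\label{eq:bochner}
-\ip{Dw}{S_kw}=\int Q(\nabla w)\qquad\text{for all }w\in\cW .
\end{equation}

\begin{lemma}\label{lem:forms}
If $V=\ext pN$, then $Q(\beta)\leq\sum_{j>k}|\beta_j|^2$.
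\end{lemma}

\begin{proof}
We have $E_{ij}=e_j\wedge\iota_{e_i}-e_i\wedge\iota_{e_j}$. With sums over $j>k$, this gives
\[
Q(\beta)=\sum|\beta_j|^2-\Big|\sum e_j\wedge\beta_j\Big|^2-\Big|\sum\iota_{e_j}\beta_j\Big|^2 .\qedhere
\]
\end{proof}

\section{Approximation of invariant sections}\label{sec:approx}

In this section $k=1$ and $X=X_1$. Equivariant functions are sections of a vector bundle $\mathcal V$ over $SM=P/O(n-1)$, which we complexify. The operator $X$ is a skew-symmetric covariant derivative along the geodesic flow $\phi_t$. Only the non-positivity of the sectional curvature is used here.

\begin{prop}\label{prop:approx}
Let $u\in L^2(SM,\mathcal V)$ satisfy $Xu=0$. There are smooth sections $u_r$, indexed by the powers of two, such that $u_r\to u$ in $L^2$ and
\[
r^{1/2}\|Xu_r\|+r^{-1/2}\|Xu_r\|_{H^1}\longrightarrow0\qquad(r\to\infty).
\]
\end{prop}

We use the calculus of pseudodifferential operators $\Psi^m$ on $\mathcal V$, including the sharp G\aa rding inequality and functions of elliptic operators \cite[Chapters II, VII and XII]{Taylor}.

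\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:convex}
There is a self-adjoint elliptic operator $\Lambda\geq1$ in $\Psi^1$, with scalar principal symbol, such that $Y=[X,\Lambda]$ and $C=[X,Y]$ are symmetric operators in $\Psi^1$ with scalar principal symbols, and $C\geq-c$.
\end{lemma}

\begin{proof}
For $\xi\in T^*SM$ let $\xi_t=\xi\circ d\phi_{-t}$. The restriction of $\xi_t$ to the vertical space defines a normal vector field $J_\xi(t)$ along the geodesic. By \eqref{eq:structure}, $J_\xi$ is a Jacobi field and $-J_\xi'$ is the restriction of $\xi_t$ to the normal horizontal space. Hence
\[
\lambda(\xi)^2=\xi(X)^2+\int_0^1|J_\xi(t)|^2\,dt
\]
is a smooth positive definite quadratic form on $T^*SM$. Let dots denote derivatives along $t\mapsto\xi_t$, and put $a=\int_0^1|J_\xi'|^2dt$. The Jacobi equation gives $\lambda\ddot\lambda+\dot\lambda^2\geq a$, and the Cauchy--Schwarz inequality gives $\dot\lambda^2\leq a$. Thus $\ddot\lambda\geq0$.

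Let $\Lambda$ be the square root of a self-adjoint differential operator $\geq1$ with principal symbol $\lambda^2$. Then $Y$ and $C$ have principal symbols $\dot\lambda$ and $\ddot\lambda$, and the sharp G\aa rding inequality gives $C\geq-c$.
\end{proof}

The operator $Y$ is essentially self-adjoint, being symmetric and of order one on a closed manifold. We need the positivity of $[X,Y]$ to survive when $Y$ is replaced by a bounded function of $Y$. The factor $s^{-3}$ in the next lemma is the key point.

\begin{lemma}\label{lem:arctan}
There is $s_0$ such that, for all $s\geq s_0$ and all smooth $w$,
\[
2\re\ip{\arctan(Y/s)w}{Xw}\leq c\big(s^{-1}\|w\|^2+s^{-3}\|w\|\|w\|_{H^1}\big).
\]
\end{lemma}

\begin{proof}
Let $T=T_t=(Y-it)^{-1}$. The operators $\Lambda^mY\Lambda^{-m}-Y$ are bounded. So for large $t$ both $T$ and $T^*$ act on $H^m$, $0\leq m\leq3$, with norm at most $c/t$. This justifies the computations below. We have
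\begin{equation}\label{eq:arctan}
\arctan(Y/s)w=\frac12\int_s^\infty(T_t+T_t^*)w\,dt .
\end{equation}
Since $TX-XT=TCT$, we get $\re\ip{(T+T^*)w}{Xw}=\re\ip{TCTw}{w}$.

The operator $Z=[Y,[Y,C]]$ belongs to $\Psi^1$. Expanding $[T,[T,C]]$ and $[T^*,[T,C]]$ gives
\begin{align*}
2TCT&=T^2C+CT^2-T^2ZT^2,\\
T^*TC+CT^*T&=T^*CT+TCT^*+T^*TZT^*T .
\end{align*}
Moreover $\frac12\int_s^\infty(T_t^2+T_t^{*2})\,dt=-sT_s^*T_s$. By the first identity, the left-hand side of the lemma equals
\[
-s\re\ip{T_s^*T_sw}{Cw}+O\big(s^{-3}\|w\|\|w\|_{H^1}\big).
\]
By the second, this equals $-\frac s2\big(\ip{CT_sw}{T_sw}+\ip{CT_s^*w}{T_s^*w}\big)$ up to an error of the same size. It remains to use $C\geq-c$ and $\|T_s\|\leq1/s$.
\end{proof}

\subsection{Proof of the approximation result}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
We write $\alpha_r=\alpha(\Lambda/r)$ for a function $\alpha$, and $\alpha'_r=\alpha'(\Lambda/r)$. Call a family $(A_r)$ \emph{localised} if $r^{-m}A_r$ is bounded in $\Psi^{-m}$ for every real $m$. By the functional calculus, the families $\alpha_r$, $r^{-1}Y\alpha_r$ and $[Y,\alpha_r]$ are localised when $\alpha\in C_c^\infty(0,\infty)$. The family
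\begin{equation}\label{eq:remainder}
r[X,\alpha_r]-Y\alpha'_r
\end{equation}
is localised as soon as $\alpha'\in C_c^\infty(0,\infty)$. Let $\omega(t)=\min(t,1/t)$ and
\[
m_r=\|\omega_ru\|^2,\qquad \e_r=m_r+m_{2r}+m_{4r}+\cdots .
\]
Then $\e_r\to0$ by the spectral theorem. For a localised family, the cases $m=\pm1$ give $\|A_ru\|^2\leq cm_r$. The same applies to $r^{-1}\Lambda A_r$.

Choose a non-decreasing function $\theta$, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$, such that $\psi=\sqrt{\theta'}$ and $\varphi(t)=\sqrt{\theta(t)-\theta(t/2)}$ are smooth. For instance, take $\theta'$ proportional to $\exp(-1/((t-1)(2-t)))$ on $(1,2)$. Put $g_s(y)=y\arctan(y/s)$ and $g_0(y)=\frac\pi2|y|$, so that $0\leq g_0-g_s\leq s$. Define
\[
\cF(s,r)=r^{-1}\ip{g_s(Y)\psi_ru}{\psi_ru}\geq0 .
\]

\emph{Step 1.} We claim that, for large $r$,
\begin{equation}\label{eq:step}
\cF(s,r)\leq\cF(s,2r)+cs^{-1}m_r\qquad\text{if }\sqrt r\leq s\leq r .
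\end{equation}
Apply Lemma \ref{lem:arctan} to $w=\varphi_ru$. The right-hand side is at most $c(s^{-1}+rs^{-3})m_r\leq cs^{-1}m_r$. Since $Xw=[X,\varphi_r]u$ and \eqref{eq:remainder} is localised, we obtain
\begin{equation}\label{eq:step2}
2r^{-1}\re\ip{g_s(Y)\varphi_ru}{\varphi'_ru}\leq cs^{-1}m_r .
\end{equation}
Let $\alpha,\beta,\chi\in C_c^\infty(0,\infty)$ be real, with $\chi=1$ on the support of $\beta$, and let $F=\arctan(Y/s)$. By \eqref{eq:arctan} we have $\|[\beta_r,F]\|\leq s^{-1}\|[\beta_r,Y]\|\leq c/s$. Consequently
\begin{align*}
&\ip{g_s(Y)\alpha_ru}{\beta_ru}-\ip{g_s(Y)(\alpha\beta)_ru}{\chi_ru}\\
&\qquad=\ip{[\beta_r,Y]F\alpha_ru}{\chi_ru}+\ip{[\beta_r,F]\alpha_ru}{Y\chi_ru}=O(rs^{-1}m_r).
\end{align*}
Up to this error, the first term thus depends only on the product $\alpha\beta$. Now $2\varphi\varphi'(t)=\psi(t)^2-\frac12\psi(t/2)^2$. So the left-hand side of \eqref{eq:step2} equals $\cF(s,r)-\cF(s,2r)+O(s^{-1}m_r)$, which proves \eqref{eq:step}.

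\emph{Step 2.} Taking $s=\sqrt r$ in \eqref{eq:step} and using $0\leq g_0-g_s\leq s$, we find
\[
\cF(0,r)\leq\cF(0,2r)+cr^{-1/2}m_r .
\]
Since $\cF(0,r)\leq cm_r\to0$, iteration gives $\cF(0,r)\leq cr^{-1/2}\e_r$. Next we use \eqref{eq:step} at the scales $r,2r,\dots,r^2/2$ with the fixed value $s=r$. This gives
\[
\cF(r,r)\leq\cF(0,r^2)+cr^{-1}\e_r\leq cr^{-1}\e_r .
\]

\emph{Step 3.} Let $h=Y(Y-ir)^{-1}\psi_ru$. As $y^2/(y^2+r^2)\leq g_r(y)/r$, we have $\|h\|^2\leq\cF(r,r)$. Set $u_r=(1-\theta_r)u$. This section is smooth and tends to $u$. By \eqref{eq:remainder},
\[
rXu_r=-\psi_rY\psi_ru+A_ru=-\psi_r(Y-ir)h+A_ru
\]
with $(A_r)$ localised. The operator $\psi_r(Y-ir)$ has norm at most $cr^{j+1}$ from $L^2$ to $H^j$. Therefore $\|Xu_r\|_{H^j}\leq cr^{j-1/2}\e_r^{1/2}$ for $j=0,1$.
\end{proof}

\section{Pestov's Identity for invariant $L^2$-functions}\label{sec:pestov}

The aim of this section is the following theorem.

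\begin{thm}[Measurable Pestov Identity]\label{thm:pestov}
Let $k\in\{1,2\}$, let $V$ be a representation of $O(N)$, and let $u\in L^2(P,V)$ be equivariant with $X_1u=\dots=X_ku=0$. Then $u\in\cW$ and
\begin{equation}\label{eq:pestov}
k\|\nabla u\|^2+\|Du\|^2=-\ip{Du}{S_ku}=\int Q(\nabla u).
\end{equation}
In particular,
\begin{equation}\label{eq:bound}
k\|\nabla u\|^2+\|Du\|^2\leq\|S_ku\|^2 .
\end{equation}
\end{thm}

The second equality in \eqref{eq:pestov} is \eqref{eq:bochner}, and \eqref{eq:bound} follows from the first by the Cauchy--Schwarz inequality. It remains to prove that $u\in\cW$ and that the first equality holds.

\subsection{The smooth identity}

The next lemma is a form of the integrated identities of \cite{Egidi}, \cite{GPSU} and \cite{CLMS2}. Let $\tilde L_{ij}$ stand either for $L_{ij}$ or, when $V$ is a representation of $O(n)$, for $L_{ij}+E_{ij}$. In both cases these operators generate an action of $O(n)$ which preserves $\|\nabla w\|$ and $\|Dw\|$. The eigenspaces of the Casimir operator $\Delta=-\sum_{i<j}\tilde L_{ij}^2$ are therefore orthogonal for both quadratic forms.

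\begin{lemma}\label{lem:smooth}
Let $w\in H^1(P,V)$ lie in a finite sum of eigenspaces of $\Delta$. Then, for each $a$,
\[
\sum_{j\neq a}\Big(\|X_jw\|^2-\ip{R_{aj}w}{\tilde L_{aj}w}\Big)=\ip{X_aw}{[\Delta,X_a]w}.
\]
\end{lemma}

\begin{proof}
By density we may assume that $w$ is smooth. By \eqref{eq:structure}, the symmetric operator $T=[\Delta,X_a]$ equals $-\sum_{j\neq a}(\tilde L_{aj}X_j+X_j\tilde L_{aj})$, and
\[
[X_a,T]=\sum_{j\neq a}\big(2X_j^2-\tilde L_{aj}R_{aj}-R_{aj}\tilde L_{aj}\big).
\]
The claim follows from $\ip{[X_a,T]w}{w}=-2\ip{X_aw}{Tw}$.
\end{proof}

\subsection{One frame flow}

\begin{proof}[Proof of Theorem \ref{thm:pestov} for $k=1$]
Enlarging $V$, we may assume that it is a representation of $O(n)$. Take $\tilde L_{ij}=L_{ij}+E_{ij}$ and $X=X_1$. On equivariant functions $\tilde L_{ij}=0$ for $i,j>1$, and $\Delta$ is the Laplacian of the fibres of $SM$. We write $w=\sum_{l\geq0}w_l$, where $w_l$ has \emph{degree} $l$, that is, $\Delta w_l=l(l+n-2)w_l$. Recall that $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$ \cite{GPSU}. For equivariant $w$, Lemma \ref{lem:smooth} reads
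\begin{equation}\label{eq:one}
\sum_{j>1}\|X_jw\|^2+\|Dw\|^2+\ip{Dw}{S_0w}=\ip{Xw}{[\Delta,X]w}.
\end{equation}
If $w$ has degree $l$, this implies
\begin{equation}\label{eq:local}
\sum_{j>1}\|X_jw\|^2+(2l+n-3)\|X_-w\|^2\leq(2l+n-1)\|X_+w\|^2+c\|w\|^2 .
\end{equation}
In particular $\|w\|_{H^1}\leq c_l(\|X_+w\|+\|w\|)$.

We next bound the first term of \eqref{eq:local} from below for $l\geq2$. Since $[\Delta,X]=-2\sum_{j>1}\tilde L_{1j}X_j-(n-1)X$, we have
\[
h:=\sum_{j>1}\tilde L_{1j}X_jw=(l-1)X_-w-(l+n-1)X_+w .
\]
From $\|h\|^2=-\sum_{j>1}\ip{X_jw}{\tilde L_{1j}h}$ and $\ip{\Delta h}{h}\leq(l+1)(l+n-1)\|h\|^2$ we get
\[
\sum_{j>1}\|X_jw\|^2\geq(1-\delta_l)\|Xw\|^2,\qquad \delta_l=1-\frac{(l-1)^2}{(l+1)(l+n-1)}=O(l^{-1}).
\]
Inserting this in \eqref{eq:local} gives
\[
(2l+n-2-\delta_l)\|X_-w\|^2\leq(2l+n-2+\delta_l)\|X_+w\|^2+c\|w\|^2,
\]
and hence
\begin{equation}\label{eq:beurling}
\|X_-w\|\leq(1+cl^{-2})\big(\|X_+w\|^2+cl^{-1}\|w\|^2\big)^{1/2}.
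\end{equation}

Now let $w$ be any smooth equivariant function. We have $X_+w_l=(Xw)_{l+1}-X_-w_{l+2}$. We iterate \eqref{eq:beurling}, using the inequality $((x+y)^2+z^2)^{1/2}\leq x+(y^2+z^2)^{1/2}$ for $x\geq0$ and the convergence of $\prod(1+cl^{-2})$. As $X_+w_j\to0$, the result is
\begin{equation}\label{eq:modes}
\|X_+w_l\|\leq c\sum_{j>l}\|(Xw)_j\|+c\Big(\sum_{j>l}j^{-1}\|w_j\|^2\Big)^{1/2}.
\end{equation}
For any $r\geq1$, splitting the first sum at $j=r$ shows that it is at most
\[
c\big(r^{1/2}\|Xw\|+r^{-1/2}\|Xw\|_{H^1}\big).
\]
It therefore tends to zero for the approximations of Proposition \ref{prop:approx}. Applying \eqref{eq:modes} to their differences, we see that their components of degree $l$ converge in $H^1$. So the component $u_l$ of $u$ lies in $H^1$, and
\[
l\,\|X_+u_l\|^2\leq c\sum_{j>l}\|u_j\|^2\longrightarrow0\qquad(l\to\infty).
\]

Finally let $w=u_0+\dots+u_p$. Then $Xw=X_+u_{p-1}+X_+u_p$, and \eqref{eq:one} gives
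\[
\|\nabla w\|^2+\|Dw\|^2+\ip{Dw}{S_0w}=\sum_{l=p-1}^{p}(2l+n)\|X_+u_l\|^2\longrightarrow0\qquad(p\to\infty).
\]
These partial sums are thus bounded in $\cW$, and by orthogonality they converge in $\cW$. Hence $u\in\cW$ and $\|\nabla u\|^2+\|Du\|^2=-\ip{Du}{S_0u}$. Since $X_1u=0$, formula \eqref{eq:bochner} for $k=0$ and $k=1$ shows that $S_0$ may be replaced by $S_1$.
\end{proof}

\subsection{Two frame flows}

\begin{proof}[Proof of Theorem \ref{thm:pestov} for $k=2$]
The rotations in the plane of $e_1,e_2$ preserve the hypotheses and all terms of \eqref{eq:pestov}. We may therefore assume that $L_{12}^2u=-m^2u$ for an integer $m$. The general case follows by summation, thanks to \eqref{eq:bound}. Constants may now depend on $m$. We take $\tilde L_{ij}=L_{ij}$, and we write $w_t$ for the component of $w$ on which $1+\Delta=t^2$, where $t\geq1$.

\emph{Step 1: an a priori bound.} Let $y\in L^2(P)$ be a scalar function with $X_1y=0$. Assume that $y$ lies in an isotypic component of $O(n-1)$, with Casimir eigenvalue $\kappa$. The map $f\mapsto(h\mapsto y(fh))$ is equivariant, with values in a finite dimensional subspace of $L^2(O(n-1))$. The case $k=1$ gives $y\in\cW$ and $\|\nabla y\|^2+\|Dy\|^2\leq c\kappa\|y\|^2$, with $c$ depending only on $M$. Also, $y_t=0$ unless $1+\kappa\leq t^2$.

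We apply this to the isotypic components of the coordinates of $u$. By orthogonality, each $u_t$ lies in $H^1$ and
\begin{equation}\label{eq:apriori}
\sum_t t^{-2}\big(\|\nabla u_t\|^2+\|Du_t\|^2\big)\leq c\|u\|^2 .
\end{equation}

\emph{Step 2: the identity with a weight.} Let $\mathcal E(w)=2\|\nabla w\|^2+\|Dw\|^2+\ip{Dw}{S_2w}$. For $0<\e,\delta<1$ put
\[
\chi(t)=(1+\e t^2)^{-1/2},\qquad\chi_\delta=\max(\chi-\delta,0),\qquad w=\sum_t\chi_\delta(t)u_t .
\]
Add the identities of Lemma \ref{lem:smooth} for $a=1,2$. The sum of their left-hand sides is $\mathcal E(w)-\|X_1w\|^2-\|X_2w\|^2-\ip{R_{12}w}{L_{12}w}$. By \eqref{eq:structure},
\[
\ip{R_{12}w}{L_{12}w}=2\ip{X_1w}{L_{12}X_2w}+\|X_1w\|^2+\|X_2w\|^2,
\]
and $\|L_{12}X_2w\|\leq(|m|+1)\|X_2w\|$. Hence
\begin{equation}\label{eq:two}
|\mathcal E(w)|\leq\sum_{a=1}^2\Big(|\ip{X_aw}{[\Delta,X_a]w}|+c\|X_aw\|^2\Big).
\end{equation}
For $a=1,2$ we have $X_au=0$, so that
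\begin{align*}
X_aw&=\sum_{t,t'}\big(\chi_\delta(t)-\chi_\delta(t')\big)(X_au_t)_{t'},\\
[\Delta,X_a]w&=\sum_{t,t'}(t'^2-t^2)\chi_\delta(t)(X_au_t)_{t'} .
\end{align*}
The $X_a$ span a copy of the standard representation, so they change a highest weight $\lambda$ of $SO(n)$ by a vector of length at most one. The Casimir eigenvalue is $|\lambda+\rho|^2-|\rho|^2$, where $\rho$ is half the sum of the positive roots. Thus only pairs with $|t'-t|\leq1+c/t$ occur. Uniformly in $\e$ and $\delta$, the two multipliers above are bounded by
\[
(1+c/t)\,\e t\chi(t)^3\qquad\text{and}\qquad(1+c/t)\,2t\chi(t).
\]
For any multiplier $\mu$, the $O(n)$-invariance of the sum over all $a$ gives
\[
\sum_{a=1}^n\Big\|\sum_{t,t'}\mu(t',t)(X_au_t)_{t'}\Big\|^2=\sum_{t,t'}\mu(t',t)^2\sum_{a=1}^n\|(X_au_t)_{t'}\|^2 .
\]
In \eqref{eq:two} we use $|\ip xy|\leq\tau^{-1}\|x\|^2+\frac\tau4\|y\|^2$ on the component $t'$, with $\tau=\e\chi(t')^2$. We then extend the sum of the resulting squares to all $a\leq n$. This yields
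\begin{equation}\label{eq:weighted}
|\mathcal E(w)|\leq\sum_t(2\e t^2+c_0\e t)\chi(t)^4\|\nabla u_t\|^2
\end{equation}
for a constant $c_0$. By \eqref{eq:apriori} the series converges and we may let $\delta\to0$. So \eqref{eq:weighted} holds for $w=\sum\chi(t)u_t$.

\emph{Step 3: removing the weight.} Since $\chi^2-\e t^2\chi^4=\chi^4$, we deduce
\[
\sum_t(2-c_0\e t)\chi(t)^4\|\nabla u_t\|^2+\frac12\sum_t\chi(t)^2\|Du_t\|^2\leq c\|u\|^2 .
\]
If $c_0\e t\geq1$, then $c_0\e t\chi^4\leq c_0^2t^{-2}$. The negative terms are therefore bounded uniformly in $\e$ by \eqref{eq:apriori}. Letting $\e\to0$ shows that $u\in\cW$. The right-hand side of \eqref{eq:weighted} then tends to zero by dominated convergence, and so $\mathcal E(u)=0$.
\end{proof}

\section{Restriction to holonomy bundles}\label{sec:holonomy}

In this section $k\in\{1,2\}$ and $N=\operatorname{span}(e_{k+1},\dots,e_n)$. It suffices to prove Theorem \ref{thm:main} on a finite cover, so we assume that the holonomy group is connected. For a holonomy bundle $\cH$ with structure group $G$ we put $K=G\cap O(N)$, with Lie algebra $\fk k$. A function is called \emph{invariant} if it is invariant under $F^1_t,\dots,F^k_t$. The action of $K$ on $\cH$ commutes with these flows.

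\subsection{General formula}

\begin{lemma}\label{lem:restrict}
Almost every holonomy bundle $\cH$ has the following property. For every representation $V$ of $O(N)$, every invariant $K$-equivariant $u\in L^2(\cH,V)$ belongs to $\cW(\cH)$ and satisfies \eqref{eq:pestov} on $\cH$.
\end{lemma}

\begin{proof}
There are countably many representations, so we fix $V$. Let first $u$ be a function on $P$ as in Theorem \ref{thm:pestov}. Approximating it rapidly in $\cW$ by smooth functions, we see that $u|_{\cH}\in\cW(\cH)$ for almost every $\cH$.

Let $\eta$ be a smooth $O(N)$-invariant function on $P$ which is constant on holonomy bundles. Theorem \ref{thm:pestov} applies to $\eta u$, and each integrand of \eqref{eq:pestov} is multiplied by $\eta^2$. The integrands are $O(N)$-invariant and $\eta$ is arbitrary. Hence $u|_{\cH}$ satisfies \eqref{eq:pestov} for almost every $\cH$.

Let $\Pi$ and $\Pi_{\cH}$ be the orthogonal projections onto the invariant functions on $P$ and on $\cH$. Both are strong limits of the powers of the operator
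\[
w\mapsto\frac1k\sum_{a=1}^k\int_\R e^{-\pi t^2}\,w\circ F^a_t\,dt .
\]
For a continuous $w$ we therefore have $(\Pi w)|_{\cH}=\Pi_{\cH}(w|_{\cH})$ for almost every $\cH$. Let $w$ range over a countable dense $\mathbb Q$-subspace of the continuous equivariant functions on $P$. The restrictions $w|_{\cH}$ are dense among the $K$-equivariant functions, because $\cH/K$ is a closed submanifold of $P/O(N)$. For almost every $\cH$ the assertion thus holds on a dense $\mathbb Q$-subspace of the invariant $K$-equivariant functions. By \eqref{eq:bound} it extends to the closure.
\end{proof}

Fix a bundle $\cH$ as in Lemma \ref{lem:restrict}. For the trivial representation, \eqref{eq:pestov} and Lemma \ref{lem:parallel} show that the invariant functions on $\cH/K$ are constant. So the compact group $K$ acts ergodically on the space of ergodic components of $\cH$, and hence essentially transitively \cite[Section 2.1]{Zimmer}. In other words, there are a closed subgroup $H\subset K$ and a measurable invariant map
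\[
\Phi:\cH\longrightarrow K/H,\qquad\Phi(fh)=h^{-1}\Phi(f)\quad(h\in K),
\]
through which all invariant functions factor. Our goal is to show that $H=K$. We write $\fk h$ for the Lie algebra of $H$.

For a symmetric bilinear form $q$ on $\fk o(N)$ and $b=(b_j)_{j>k}\in N\otimes\fk o(N)$ we set $q(b,b)=\sum q(b_j,b_j)$ and
\[
Q_q(b)=\sum_{i,j>k}\Big(q\big(b_i,[E_{ij},b_j]\big)+\frac12q\big([b_i,b_j],E_{ij}\big)\Big).
\]
A vector $z$ in a representation of $O(N)$ defines the form $q_z(A,A')=\ip{Az}{A'z}$. We have
\[
\ip{b_iz}{E_{ij}b_jz}=q_z\big(b_i,[E_{ij},b_j]\big)-\ip{b_jb_iz}{E_{ij}z}.
\]
Summing and using $E_{ji}=-E_{ij}$, we obtain
\begin{equation}\label{eq:Qz}
Q(bz)=Q_{q_z}(b).
\end{equation}
The next proposition is a measurable, dynamical counterpart of the Bochner formulas for $G$-structures in \cite{BH}.

\begin{prop}\label{prop:general}
Write $\Phi=\gamma H$ with $\gamma:\cH\to K$ measurable. There are square integrable functions $b$ and $d$, with values in $N\otimes\fk k$ and $\ext2TM\otimes\fk k$, and a bounded function $\sigma$ with values in $\ext2TM\otimes\fk o(N)$, such that for every $H$-fixed vector $z$ in a representation of $O(N)$
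\begin{equation}\label{eq:torsion}
\sum_i\gamma_{ij}X_i(\Phi z)=\gamma b_jz\quad(j>k),\qquad D(\Phi z)=\gamma dz,\qquad S_k(\Phi z)=\gamma\sigma z .
\end{equation}
Every $H$-invariant symmetric bilinear form $q$ on $\fk o(N)$ with $\fk h\subset\ker q$ satisfies
\begin{equation}\label{eq:general}
\int_{\cH}\big(k\,q(b,b)+q(d,d)\big)=-\int_{\cH}q(d,\sigma)=\int_{\cH}Q_q(b).
\end{equation}
\end{prop}

\begin{proof}
Every closed subgroup of $O(N)$ is the stabiliser of a vector in some representation. Let $z_0$ have stabiliser $H$. Then $\Phi z_0\in\cW(\cH)$, and every $\Phi z$ is a smooth function of $\Phi z_0$. By the chain rule, the derivatives of $\Phi z_0$ are almost everywhere tangent to the orbit $Kz_0$. We define $b$ and $d$, with coefficients in $\fk k\cap\fk h^\perp$, by \eqref{eq:torsion} for $z_0$. The chain rule then gives these formulas for all $z$. We put $\sigma=\sum_{k<i<j}\mathcal B(v_i\wedge v_j)\otimes\gamma^{-1}E_{ij}\gamma$.

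The form $Q$ does not depend on the orthonormal basis of $N$. Computing in the basis $(\gamma e_j)$ and using \eqref{eq:Qz}, we see that \eqref{eq:pestov} for $\Phi z$ is \eqref{eq:general} for $q=q_z$.

Since \eqref{eq:general} is linear in $q$, it remains to show that the forms $q_z$ span the space of $H$-invariant symmetric forms on $\fk o(N)/\fk h$. Suppose that an $H$-invariant symmetric tensor $\sum T^{\alpha\beta}A_\alpha\otimes A_\beta$, with $A_\alpha\in\fk h^\perp$, annihilates all $q_z$. In every representation, the operator $T=\sum T^{\alpha\beta}A_\alpha A_\beta$ is symmetric and preserves the space of $H$-fixed vectors. On this space $\ip{Tz}{z}=0$, so $Tz=0$. By the Peter--Weyl theorem, the invariant differential operator on $O(N)/H$ defined by $T$ vanishes. Its principal symbol is the given tensor, which is therefore zero.
\end{proof}

\subsection{Admissible subgroups}

\begin{defin}
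A closed connected subgroup of $K$, with Lie algebra $\fk l$, is \emph{admissible} if it preserves a positive semi-definite form $q$ on $\fk o(N)$ such that $\ker q\cap\fk k=\fk l$ and $Q_q(b)\leq k\,q(b,b)$ for all $b\in N\otimes\fk k$.
\end{defin}

\begin{lemma}\label{lem:criterion}
If $H\neq K$, then $\fk h\neq\fk k$, and the identity component $H^0$ is not contained in any admissible subgroup with $\fk l\neq\fk k$.
\end{lemma}

\begin{proof}
Suppose that all $b_j$ take values in the Lie algebra of a closed subgroup $H_1$ with $H\subset H_1\subset K$. Choose $z$ with stabiliser $H_1$. By \eqref{eq:torsion} we have $\nabla(\Phi z)=0$, so $\Phi z$ is constant by Lemma \ref{lem:parallel}. Equivariance then forces $H_1=K$. If $\fk h=\fk k$, this applies to $H_1=H$, which proves the first assertion.

Now let $H'\supset H^0$ be admissible, with Lie algebra $\fk l$ and form $q$. Let $\bar q$ be the average of $q$ over $H$. It satisfies the same inequality as $q$, because $H$ preserves $N\otimes\fk k$. Its kernel in $\fk k$ is $\fk h_1=\bigcap_{h\in H}\Ad_h\fk l$, which contains $\fk h$.

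Comparing the first and the last member of \eqref{eq:general} gives $\bar q(d,d)=0$ almost everywhere. The middle member then vanishes, so $\bar q(b,b)=0$ as well. Hence the $b_j$ take values in $\fk h_1$. This is the Lie algebra of the closed group $H_1=H\cdot\bigcap_{h\in H}hH'h^{-1}$. Thus $H_1=K$ and $\fk l=\fk k$.
\end{proof}

We now give a test for admissibility. Let $\fk m=\fk k\cap\fk l^\perp$ and $q(A,A)=|A^{\fk m}|^2$, where superscripts denote orthogonal projections. By the $\fk l$-invariance of $q$, the value $Q_q(b)$ does not change if elements of $\fk l$ are added to the $b_j$. For $b\in N\otimes\fk m$, the invariance of the inner product gives
\[
Q_q(b)=\frac12Q(b)+\frac12Q^{\fk l}(b),\qquad Q^{\fk l}(b)=\sum_{i,j>k}\ip{b_i}{[E_{ij}^{\fk l},b_j]},
\]
where $Q$ refers to the representation $\fk o(N)=\ext2N$. By Lemma \ref{lem:forms}, the subgroup is admissible if
\begin{equation}\label{eq:test}
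Q^{\fk l}(b)\leq(2k-1)|b|^2\qquad\text{for all }b\in N\otimes\fk m .
\end{equation}

If $(h_\alpha)$ is an orthonormal basis of $\fk l$, then $Q^{\fk l}$ is the quadratic form of the operator $-\sum h_\alpha\otimes h_\alpha$ on $N\otimes\fk m$. This is the analogue for $\fk l$ of the conformal weight operator of \cite{CGH}. Its eigenvalues depend only on the isomorphism class of the $\fk l$-module $\fk m$. It equals half the difference between the Casimir operator of the tensor product and the sum of those of the two factors. On a product of irreducible modules with highest weights $\mu$ and $\nu$, its largest eigenvalue is therefore $\ip\mu\nu$. It follows that
\begin{equation}\label{eq:weights}
Q^{\fk l}(b)\leq\max\ip\mu\nu\,|b|^2,
\end{equation}
where $\mu$ and $\nu$ run over the weights of $N$ and of $\fk m$.

Let $\pm\mu_1,\pm\mu_2,\dots$ be the non-zero weights of $N$, repeated according to multiplicity. On a Cartan subalgebra $\fk t$ of $\fk l$ we have $\sum_i\mu_i(x)^2=|x|^2$. Hence
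\begin{equation}\label{eq:frame}
\sum_i|\mu_i|^2=\dim\fk t,\qquad |\mu_i|^2\leq\frac1p\quad\text{if the pair $\pm\mu_i$ occurs $p$ times.}
\end{equation}
Every $\nu$ is a sum of two weights of $N$, so $\ip\mu\nu\leq2\max|\mu_i|^2\leq2$. This proves the following lemma.

\begin{lemma}\label{lem:two}
For $k=2$, every closed connected subgroup of $K$ is admissible.\qed
\end{lemma}

For one flow we have to look more closely.

\begin{lemma}\label{lem:one}
Let $k=1$ and let $H'$, with Lie algebra $\fk l$, be maximal among the proper closed connected subgroups of $K^0$. Then $H'$ is admissible in each of the following cases.
\begin{itemize}
\item[(a)] The algebra $\fk l$ projects onto every simple ideal of $\fk k$.
\item[(b)] It does not project onto a simple ideal $\fk s$ of one of these types: $\fk s\cong\fk{su}(2)$, or $\fk s$ is $\fk{sp}(m)$, $\fk{su}(m)$ or $\fk{so}(m)$ and $N$ is the sum of its standard representation and a trivial one. For $\fk{so}(m)$ we require $m\geq6$.
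\end{itemize}
\end{lemma}

\begin{proof}
If $\fk p\subset\fk o(N)$ satisfies $[\fk p,\fk p]\subset\fk l$, then $Q^{\fk l}=Q$ on $N\otimes\fk p$. By Lemma \ref{lem:forms}, the test \eqref{eq:test} therefore holds whenever $\fk m$ is isomorphic to such an $\fk l$-module $\fk p$.

(a) If $\fk l\supset[\fk k,\fk k]$, then $\fk m$ is central and we take $\fk p=\fk m$. Otherwise, by Goursat's lemma and maximality, $\fk l$ is the sum of the graph of an isomorphism between two simple ideals, of the other simple ideals and of the centre. We take this graph as $\fk p$.

(b) By maximality $\fk l=\fk l_0\oplus(\fk k\cap\fk s^\perp)$ with $\fk l_0$ maximal in $\fk s$. Only $\fk l_0$ acts non-trivially on $\fk m$, so we may use the weights of $\fk l_0$ in \eqref{eq:weights} and \eqref{eq:frame}. If $(\fk s,\fk l_0)$ is a symmetric pair, we take $\fk p=\fk m$. This covers $\fk s\cong\fk{su}(2)$.

Let $\fk s=\fk{sp}(m)$. Each pair of weights of $\mathbb H^m$ occurs at least twice. So $|\mu_i|^2\leq\frac12$, and \eqref{eq:test} holds.

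Let $\fk s=\fk{su}(m)$. If $\fk l_0$ is reducible on $\C^m$, then $\fk l_0=\fk s(\fk u(p)\oplus\fk u(m-p))$ and the pair is symmetric. Otherwise $\fk l_0$ is semisimple, say of rank $r$. Let $\mu$ be the highest weight of $\C^m$ and let $o$ be the cardinality of its Weyl orbit. By \eqref{eq:frame} we have $o|\mu|^2\leq r$, so we are done if $o\geq2r$.

For a simple algebra of rank $r$, a non-zero Weyl orbit has at least $r+1$ elements. It has at least $2r$ elements, except for the regular simplices in type $A_r$. If $\fk l_0$ has several simple ideals, of ranks $r_i$, then $o\geq\prod(r_i+1)\geq2r$. There remains the case of a regular simplex, where $|\mu|^2\leq r/(r+1)$. All weights of $\C^m$ lie in its convex hull, so their inner products lie in $[-|\mu|^2/r,|\mu|^2]$. The weights of $\fk m$ are differences of weights of $\C^m$. The maximum in \eqref{eq:weights} is thus at most $(1+1/r)|\mu|^2\leq1$.

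Let $\fk s=\fk{so}(m)$ with $m\geq6$. It suffices to find a non-zero $\fk l_0$-fixed vector $z\in\ext p\R^m$ with $0<p<m$. Indeed, $\ker q_z\cap\fk k=\fk l$ by maximality, and $q_z$ satisfies the required inequality by \eqref{eq:Qz} and Lemma \ref{lem:forms}.

Suppose that there is no such $z$. We follow Kostant \cite{Kostant}. The algebra $\fk l_0$ is irreducible on $\R^m$, since it would fix the volume form of an invariant subspace. For an orthonormal basis $(h_\alpha)$ of $\fk l_0$, the invariant $4$-form $\sum h_\alpha\wedge h_\alpha$ vanishes. This means that the projection $\ext2\R^m\to\fk l_0$ satisfies the Bianchi identity. It is then the curvature operator of a compact simply connected symmetric space with holonomy algebra $\fk l_0$. The real cohomology of this space consists of the $\fk l_0$-fixed forms, so it is that of $S^m$.

By \cite[Theorem 1]{Wolf}, the only compact simply connected symmetric spaces with the real cohomology of a sphere are the round spheres and $SU(3)/SO(3)$. The first possibility gives $\fk l_0=\fk{so}(m)$ and the second gives $m=5$. Both are excluded.
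\end{proof}

\subsection{Consequences for invariant functions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $k=1$ for (i) and $k=2$ for (ii). It suffices to show that $H=K$ for almost every $\cH$, since then the invariant functions on $\cH$ are constant. For $k=2$ this follows from Lemmas \ref{lem:criterion} and \ref{lem:two}, applied to $H^0$.

Let $k=1$. Write $G=\prod G_i$ and $\R^n=\bigoplus U_i$ according to the de Rham decomposition. For almost every $\cH$ the component $a_i$ of $e_1$ in each $U_i$ is non-zero. The group $K$ is the product of the stabilisers $K_i\subset G_i$ of the $a_i$.

Suppose that the $i$-th factor is symmetric and non-flat. The horizontal vector fields in the directions of $U_i$ generate a measure preserving action on $\cH$ of the identity component $\Gamma_i$ of its isometry group. This is a simple Lie group containing $G_i$. The frame flow is the product of $\exp(ta_i)$ and of a flow which commutes with $\Gamma_i$. By Mautner's lemma (see \cite{Moore}), an invariant function is fixed by the two horospherical subgroups of $a_i$. These generate $\Gamma_i$. Hence the normal subgroup $K_i$ acts trivially on $K/H$, that is, $K_i\subset H$.

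Suppose now that $H\neq K$. By Lemma \ref{lem:criterion}, $H^0$ lies in a maximal proper closed connected subgroup $H'$ of $K^0$, and $H'$ is not admissible. By Lemma \ref{lem:one}(a), its Lie algebra fails to project onto some simple ideal $\fk s$ of $\fk k$. By the previous paragraph, $\fk s$ belongs to a non-symmetric factor.

According to Berger's list, the Lie algebra of $K_i$ for this factor is $\fk{so}(m)$, $\fk u(m)$ or $\fk{sp}(m)\oplus\fk{sp}(1)$. The simple ideals of $\fk{so}(3)$ and $\fk{so}(4)$ are isomorphic to $\fk{su}(2)$. The case of $\fk{so}(5)$ acting on $\R^5$ comes from the holonomy group $SO(6)$, which is excluded by hypothesis. So Lemma \ref{lem:one}(b) applies and $H'$ is admissible, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ergodic}]
If the holonomy group is transitive on the unit sphere, any two holonomy bundles differ by an element of $O(n-1)$. This group commutes with $F^1_t$. The frame flow is therefore ergodic on every holonomy bundle as soon as it is ergodic on one of them. This gives (i) and (ii). In dimension three every $2$-vector is decomposable, so non-positive sectional curvature is equivalent to $\cR\leq0$. An oriented $3$-manifold with irreducible universal cover has holonomy group $SO(3)$. Hence (iii) follows from (i).
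\end{proof}

\section{From frame flows to intrinsic parallel transport}\label{sec:grass}

Let $1\leq k\leq n$, and let $\tilde\pi:P\to\grass$ send a frame to the oriented span of its first $k$ vectors. A function $\varphi\in L^2(\grass)$ is invariant under intrinsic parallel transport if $\varphi\circ\tilde\pi$ is invariant under $F^1_t,\dots,F^k_t$. It is parallel if $\varphi\circ\tilde\pi$ is parallel. If $A=\tilde\pi(f)$, then $G(A)$ is the image of the holonomy bundle through $f$.

\begin{proof}[Proof of Theorem \ref{thm:grass}]
For $k\geq2$ the first assertion is a special case of Theorem \ref{thm:main}(ii). For $k=1$ it follows from \eqref{eq:bound} for the trivial representation.

Let $U$ belong to a countable base of the topology of $\grass$. The set $I(U)=\bigcup_{A\in U}I(A)$ is open and invariant under intrinsic parallel transport. Its indicator function is therefore parallel. If a holonomy bundle meets $\tilde\pi^{-1}(U)$, it does so in a set of positive measure. Hence $\tilde\pi^{-1}(I(U))$ has full measure in almost every such bundle.

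It follows that, for almost every $A$, the condition $G(A)\cap U\neq\emptyset$ implies $A\in I(U)$, that is, $I(A)\cap U\neq\emptyset$. Outside a countable union of null sets this holds for all $U$ in the base, and then $I(A)$ is dense in $G(A)$.
\end{proof}

\begin{rmk}
We do not know whether the exception in Theorem \ref{thm:main}(i) is necessary. It comes from a single subgroup, the irreducible $SO(3)\subset SO(5)$, which fixes no form of degree between one and four. For the form $q(A,A)=|A^{\fk m}|^2$ of this subgroup, the maximum of $Q_q(b)/q(b,b)$ is $\frac12(1+\frac65)=\frac{11}{10}$. This is small enough for two flows but not for one. For $n\geq4$ it also remains open whether $\cR\leq0$ can be replaced by non-positive sectional curvature.
\end{rmk}

\end{document}
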